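# The Cohen–Lenstra heuristics at the characteristic: prime discriminants and independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over large finite fields of odd characteristic $p$, we show that the $p$-rank of the class group of an imaginary quadratic function field is independent, in the sense of moments, of the prime-to-$p$ part, of the $L$-values, and of the primality of the discriminant.

## 1. Introduction

This paper establishes the Cohen–Lenstra moments of the $p$-rank for quadratic function fields of characteristic $p$ and prime discriminant, together with the predicted independence between $p$ and the other primes.

Let $p$ be an odd prime, $q$ a power of $p$ and $n=2g+1$. Write $\mathcal H_n$ for the set of monic squarefree $f\in\mathbb F_q[x]$ of degree $n$. For such an $f$, let $\mathrm{Cl}_f$ be the class group of $\mathbb F_q[x,\sqrt f]$ and $\chi_f$ the associated quadratic character. By a *weight* we mean a product of a fixed number of functions of the following kinds:

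1. the von Mangoldt function or the Möbius function of $f$;
2. $\#\mathrm{Sur}(\mathrm{Cl}_f,H)$, for a finite abelian group $H$ of order prime to $p$;
3. $L(s,\chi_f)$, with $\operatorname{Re}s\ge 1/2$.

**Theorem 1.** *For each $r\ge1$ there are $\delta_r>0$ and $n_0$, depending only on $p$ and $r$, such that for every weight $w$ and every odd $n\ge n_0$,*
$$\Big|\sum_{f\in\mathcal H_n}w(f)\,\#\mathrm{Sur}\big(\mathrm{Cl}_f,(\mathbb Z/p)^r\big)-\sum_{f\in\mathcal H_n}w(f)\Big|\le C^nq^{(1-\delta_r)n},\tag{1}$$
*with $C$ independent of $q$ and $n$. In particular, for every fixed $q$ large in terms of $p$ and $r$,*
$$\lim_{n\to\infty}\ \operatorname*{Avg}_{f\in\mathcal H_n\text{ irreducible}}\#\mathrm{Sur}\big(\mathrm{Cl}_f,(\mathbb Z/p)^r\big)=1.\tag{2}$$
*Moreover, if $A$ is an abelian group of odd order with elementary Sylow $p$-subgroup, and $q$ is large in terms of $p$ and $A$, then*
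$$\lim_{n\to\infty}\ \operatorname*{Avg}_{f\in\mathcal H_n}\#\mathrm{Sur}(\mathrm{Cl}_f,A)=\#(\wedge^2A)[q-1].\tag{3}$$

Formulas (1) and (2) are proved in §5.1, and (3) in §5.3. They come from Theorem 4.1.1, which computes the cohomology of the Igusa covers of configuration space with arbitrary tame coefficients, in a linear range that does not depend on the coefficients. We treat only the $p$-torsion, not its higher powers, and we do not make $\delta_r$ explicit.

Points of order $p$ on the Jacobian are the differentials fixed by the Cartier operator. In §4 we adjoin them one at a time by a cohomological circle method, in the spirit of Browning–Sawin [BS] and Sawin [Sa]. The nonzero major arcs contribute exactly zero. On the minor arcs the phase has critical points where the differentials degenerate, and we remove these by dividing it by a bounded power of some leading coefficients. Rescaling $x$ leaves enough positivity to afford the division. That a bounded power suffices is a uniform Łojasiewicz inequality, proved in §3 by differentiating relations in the manner of Ax [Ax]. The resulting deformations fix the multiple roots of $f$, and so they preserve any tame coefficient system.

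The heuristics are due to Cohen–Lenstra [CL] and, for function fields, to Friedman–Washington [FW]. The theorems of Ellenberg–Venkatesh–Westerland [EVW] and Landesman–Levy [LL] concern groups of order prime to $q$. At the characteristic, Cais–Ellenberg–Zureick-Brown [CEZ] derived the Cohen–Lenstra law from a random model, and the monodromy computed by Achter–Pries [AP] governs the limit $q\to\infty$ with $g$ fixed. See also [BSW] for the mean size of the $3$-torsion over global fields, and [GTW] for $a$-numbers in characteristic three.

## 2. Settings and preliminary results on sheaves

### 2.1. Basic notation

Put $k=(p-1)/2$, $\mathbb F=\overline{\mathbb F}_p$ and $t=x^p$. We identify $\mathbb A^n$ with the monic polynomials of degree $n$, and let $\mathrm{Conf}\subset\mathbb A^n$ be the squarefree locus. Cohomology is geometric, with $\overline{\mathbb Q}_\ell$-coefficients for some $\ell\ne p$. The Artin–Schreier sheaf is $\mathcal L_\psi$.

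For an $\mathbb F_p$-algebra $R$, let $\mathsf C\colon R[x]\to R[t]$ be the $R[t]$-linear map sending $x^{p-1}$ to $1$ and $1,\dots,x^{p-2}$ to $0$. Call $h$ *$f$-exact* if $\mathsf C(f^kh)=0$, and put
$$E_f(h)=\mathsf C(f^kh)-h^p .$$
For $f\in\mathbb A^n$ this is an additive map $\mathbb F[x]_{<g}\to\mathbb F[t]_{<g}$ with finite kernel. The subscripts bound the degree in the displayed variable.

Let $f$ be squarefree, and let $J_f$ be the Jacobian of $C_f\colon y^2=f$. The equation $E_f(h)=0$ says that $h\,dx/y$ is fixed by the Cartier operator. Hence $\ker E_f\simeq J_f[p](\mathbb F)$, compatibly with the Galois action [Se]. Let $V_r$ be the variety of $(f,h_1,\dots,h_r)$ with $f\in\mathrm{Conf}$ and with $h_1,\dots,h_r\in\ker E_f$ independent over $\mathbb F_p$. Thus $V_0=\mathrm{Conf}$. For $c\in\mathbb F_p^r$ write $c\cdot h=\sum c_ih_i$.

Let $h[j]$ be the coefficient of $x^{g-j}$ in $h$. We let $\mathbb G_m$ act with weight $2j-1$ on $h[j]$ and with weight $2j$ on the coefficient of $x^{n-j}$ in $f$. The coefficient of $t^i$ in $E_f(h)$ then has weight $p(2g-1-2i)$. If $pj\le g$, then
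$$\text{coefficient of }t^{g-j}\text{ in }E_f(h)=h[pj-k]+\big(\text{a polynomial in }f\text{ and the }h[i],\ i<pj-k\big).\tag{4}$$
An index is *free* if it is not of the form $pj-k$. At least half of the indices $1,\dots,u$ are free, for any $u$.

**Lemma 2.1.1.** *The $f\in\mathbb A^n$ admitting at least $c$ linearly independent $f$-exact polynomials of degree $<g$ form a closed set of codimension $\ge c$.*

*Proof.* Write $f=s^2f_1$ with $f_1$ squarefree. Since $\mathsf C(f^ksh)=s^p\mathsf C(f_1^kh)$, we have $c\le\deg s+a$, where $a$ is the $a$-number of $y^2=f_1$. The $a$-number is at most the genus minus the $p$-rank. Hyperelliptic curves of genus $\gamma$ and $p$-rank $\le\gamma-a$ have codimension $a$ [GP, Theorem 1]. So the pairs $(s,f_1)$ with given $\deg s$ and $a$ have dimension at most $n-\deg s-a$. ∎

### 2.2. Tame coefficient systems

A *tame coefficient system* is a $\mathbb G_m$-equivariant lisse sheaf $\mathcal F$ on $\mathrm{Conf}_{\mathbb F_q}$ whose pullback to the space of ordered roots is tamely ramified at every divisorial valuation. All pullbacks of $\mathcal F$ are again denoted $\mathcal F$.

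**Lemma 2.2.1.** *Let $f_0=P_0G_0$ be a monic factorization, with $G_0$ squarefree and prime to $P_0$. On some étale neighbourhood of $f_0$ in $\mathbb A^n$ it extends to a factorization $f=PG$, and $\mathcal F$ is a pullback along $f\mapsto P$.*

*Proof.* The map $(P,G)\mapsto PG$ is étale at $(P_0,G_0)$. Let $\mathcal F_0$ be the pullback of $\mathcal F$ under $(P,G)\mapsto PG_0$, and put $\mathcal E=\mathcal Hom(\mathcal F_0,\mathcal F)$.

Order the roots of $P$ and blow up the partial diagonals. The boundary becomes a normal crossings divisor relative to the space of $G$, and $\mathcal E$ is tame along it. The direct image of $\mathcal E$ across this divisor therefore commutes with base change in $G$ [SGA4½, Appendice to Th. finitude, 1.3.3 and 2.4]. By proper base change and passage to invariants under the symmetric group, the same holds for its direct image across the discriminant of $P$.

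So the identity section over $G=G_0$ extends to an étale neighbourhood. It is an isomorphism, because the squarefree locus of a connected neighbourhood is connected. ∎

### 2.3. Some facts on sheaves

Below $z$ is a coordinate, and $\jmath$, $\imath$ are the inclusions of $\{z\ne0\}$ and $\{z=0\}$.

**(S1)** Let $\mathbb G_m$ act linearly on a product of affine spaces $B\times A^+\times A^-$, with zero, positive and negative weights respectively. Let $z$ be a homogeneous coordinate on $A^+$ and $\mathcal K$ an equivariant complex on $\{z\ne0\}$. Then $(R\jmath_*\mathcal K)|_{B\times A^+}$ has zero $!$-restriction to $B$ and zero $!$-pushforward to $B$. Indeed, by Braden's theorem [Br], both equal the restriction to $B$ of the $!$-restriction of $R\jmath_*\mathcal K$ to $B\times A^-$.

**(S2)** The Fourier transform on a trivial vector bundle of rank $D$, taken without shift, commutes with inverse and direct images in the base. The $!$-pushforward of $\mathrm{FT}(\mathcal K)$ to the base is $\mathcal K|_0(-D)[-2D]$ [La, §§1.2–1.3].

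**(S3)** Let $\mathcal K$ be a sheaf on $X\times\mathbb G_m$ with $\dim X\le d$. By Artin's theorem, $\mathcal N=\imath^*R\jmath_*\mathcal K$ lies in ${}^pD^{\le d+1}$ [BBD, 4.1.1]. Suppose $S\subset X$ is locally closed and the stalks of $\mathcal N|_S$ vanish outside a set of dimension $s$. Then $H^i_c(S,\mathcal N)=0$ for $i>d+1+s$.

## 3. The linearized equations

### 3.1. A uniform inequality

Let $f=PG$ with $P,G$ monic and $\mu=\deg P$. Let $m\ge0$ and put $\nu=pm+(k+1)\mu$. Given $h_1,\dots,h_r\in R[x]_{<g}$, define
$$\mathsf D\colon R[x]_{<n-\mu-\nu}\oplus R[x]_{<g-\nu}^{\,r}\to R[t]_{<g-m-\mu}^{\,r},\qquad \mathsf D(b,\xi)_i=\mathsf C(G^k\xi_i+kG^{k-1}h_ib).$$
Replacing $G$ by $G+P^{k+1}b$ and $h_i$ by $h_i+P^{k+1}\xi_i$ changes $E_f(h_i)$ by $P^p$ times an element of $R[t]_{<g-m-\mu}$. The linear part of that element is $\mathsf D(b,\xi)_i$.

Let $L\supset\mathbb F$ be an algebraically closed field, complete for a nontrivial nonarchimedean absolute value. Let $\mathcal O$ be its ring of integers and $\kappa$ its residue field. We use the Gauss norm on $L(x)$, and a bar denotes reduction.

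**Proposition 3.1.1.** *Fix $r\ge1$. For every sufficiently small $\delta>0$ there is an integer $N$ such that, for all large $g$, some closed set $Z\subset\mathbb A^n_{\mathbb F}$ of dimension $\le n-\delta g$ has the following property.*

*Take data as above over $\mathcal O$, with $\mu,m\le11\delta g$, with $\bar f\notin Z$, and with $\bar G$ squarefree and prime to $\bar P$. Suppose that $0<\beta<1$ and*
$$|c\cdot h|\ge\beta\quad(0\ne c\in\mathbb F_p^r),\qquad |E_f(h_i)|\le\beta^N\quad(1\le i\le r).$$
*Then the image of $\mathsf D$ contains every vector of norm $\le\beta^N$.*

To define $Z$, consider the systems of equations
$$E_f(h_i)=0,\qquad\mathsf C(f^ke_a)=0,\qquad\Theta(h_1,\dots,h_r,e_1,\dots,e_{p-1})=c_0f+c_1f'.\tag{5}$$
Here $\deg e_a\le d$, and $\Theta$ is a linear or quadratic form. Its coefficients, like $c_0$ and $c_1$, are polynomials in $x$ of degree $\le d'$. The unknowns are the roots of $f$ and the coefficients of all the other polynomials. We allow all $d,d'\le2g$.

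For each subset of the scalar equations, the locus where they vanish with independent differentials is smooth. Whenever its dimension is $\le n-\delta g$, we put the closure of its image in $\mathbb A^n$ into $Z$. We also put into $Z$ the locus of Lemma 2.1.1 with $c=\delta g$.

### 3.2. Passage to the limit

Suppose the proposition fails. Then there is a sequence of counterexamples with $\delta\to0$ and $N,g\to\infty$. Until the end of §3 every object is a sequence, and limits are taken along a fixed nonprincipal ultrafilter.

Call $v\in L(x)$ *moderate* if $|v|\le\beta^{-C}$ for some constant $C$, and *negligible* if $|v|\le\beta^C$ for every constant $C$. We write $\approx$ for equality up to a negligible term. A polynomial is *small* if its degree is $o(g)$.

The moderate elements modulo the negligible ones form a field $K$, on which $d/dx$ and $\mathsf C$ act. Let $K_0$ be the subfield generated by the moderate small polynomials, and put $F=K_0^p$. The elements $1,x,\dots,x^{p-1}$ form a basis both of $K$ over $K^p$ and of $K_0$ over $F$.

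Let $\mathcal A$ be the ring of uniformly moderate $L$-valued functions on the roots of $G$, modulo those that are uniformly negligible outside $o(g)$ roots. It is reduced. A polynomial $v$ satisfies $|v(b)|=|v|$ at all but at most $\deg v$ roots $b$ of $G$. Hence evaluation $v\mapsto\hat v$ makes $\mathcal A$ a $K_0$-algebra, and it is injective on classes of polynomials of degree $\le g+o(g)$.

**Lemma 3.2.1.** *There are $G$-exact $e_1^0,\dots,e^0_{p-1}\in\mathcal O[x]$ of degree $g+o(g)$ whose reductions form a $\kappa[t]$-basis of the $\bar G$-exact polynomials. There is also a small $d_0\in\mathcal O[t]$, with $\bar d_0\in\kappa^\times$, having the following property. If $\eta\in\mathcal O[x]$ has degree $\le g+o(g)$ and $\mathsf C(G^k\eta)\approx0$, then $d_0\eta\approx\sum s_ae_a^0$ with small $s_a\in\mathcal O[t]$.*

*Proof.* The map $\mathsf C\bar G^k\colon\kappa[x]\to\kappa[t]$ is onto, since $\bar G^k$ has no root of multiplicity $\ge p$. Its kernel has a basis $\bar e_a^0$ whose degrees are distinct modulo $p$. These degrees omit exactly the class $-1-k\deg G$.

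The wedge of $p-1$ exact polynomials, viewed as a functional, is a multiple $c(t)\,\mathsf CG^k$. The $x$-degree of $c$ is at most the sum of their degrees minus $k\deg G$, up to $O(1)$. For the $\bar e^0_a$ we have equality up to $O(1)$, and $c$ is a nonzero constant. So their degrees sum to $(p-1)g+o(g)$. Each degree is at least $g-o(g)$, because the polynomials $t^j\bar P^{k+1}\bar e_a^0$ are $\bar f$-exact and $\bar f\notin Z$. Thus each degree is $g+o(g)$.

Let $d$ be at least the largest of these degrees. Reducing a preimage by the $\bar e_a^0$ shows that $\mathsf C\bar G^k$ maps the polynomials of degree $\le d$ onto those of $t$-degree $\le(d+k\deg G-p+1)/p$. By Nakayama's lemma the same holds over $\mathcal O$. So the $\bar e_a^0$ lift to exact polynomials, and $\eta$ differs negligibly from an exact polynomial of degree $\le g+o(g)$. Cramer's rule and the bound on $\deg c$ now give $d_0$ and the $s_a$. ∎

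Put $e_a=P^{k+1}e_a^0$ and $y=(y_j)=(h_1,\dots,h_r,e_1,\dots,e_{p-1})$. The $e_a$ are $f$-exact and are linearly independent over $K^p$.

Let $b$ be a root of $G$. Modulo $(x-b)^p$ the $e_a$ form a basis of the kernel of $\mathsf Cf^k$, which is a direct summand containing $(x-b)^{p-1}$. Write
$$(x-b)^{p-1}\equiv\sum_au_a(b)e_a\pmod{(x-b)^p}.\tag{6}$$
The functions $u_a$ generate the unit ideal of $\mathcal A$.

**Lemma 3.2.2.** *Suppose that $\Theta(y)\approx c_0f+c_1f'$, with small integral coefficients. There is a set $I$ consisting of all but $o(g)$ roots of $G$, and for each $b\in I$ an integral tangent vector, such that:*

- *it has $\dot b=1$, and it fixes the other roots in $I$, the roots of $P$, and $\Theta,c_0,c_1$;*
- *the derivatives of the equations (5) along it are negligible, uniformly in $b$.*

*Proof.* The equations (5) hold up to a negligible error, of norm at most some $\epsilon\in(0,1)$. Let $\rho$ be the number of elementary divisors of their Jacobian matrix with norm $>\epsilon^{1/3}$. Some $\rho\times\rho$ submatrix has an inverse of norm $<\epsilon^{-1/3}$. By Hensel's lemma, the corresponding $\rho$ equations have an exact solution with the same reduction and with independent differentials.

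Since $\bar f\notin Z$, the number of unknowns exceeds $\rho+n-\delta g$. So the Jacobian has norm $\le\epsilon^{1/3}$ on a direct summand of rank $>n-\delta g$. Fixing $\Theta,c_0,c_1$ and the roots of $P$ leaves a summand $T$ of rank $\ge n-o(g)$.

If a vector of $\bar T$ fixes every root, its components $\dot y_j$ are $\bar f$-exact of degree $\le g+o(g)$. Such vectors form a space of dimension $o(g)$. Hence $T\to\mathcal O^I$ is onto for a suitable $I$. ∎

### 3.3. Relations with small coefficients

In $K\otimes_F\mathcal A$ put $\varepsilon=x\otimes1-1\otimes\hat x$ and $\mathbf e=\sum e_a\otimes u_a$. Note that $\varepsilon^p=0$.

**Lemma 3.3.1.** *Let $\Theta$ be a linear or quadratic form over $K_0$, and suppose that $\Theta(y)=c_0f+c_1f'$ in $K$, with $c_0,c_1\in K_0$. In the linear case assume $c_0=c_1=0$. Then $\Psi=\sum_j\partial_j\Theta(y)\otimes\hat y_j$ satisfies*
$$\mathbf e\,\Psi=2c_1f\,\varepsilon^{p-2}.$$

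*Proof.* We may clear denominators and assume that all coefficients are integral. Take the tangent vector attached to $b\in I$. Put $\lambda=\dot f/f$ and $\nabla y_j=\dot y_j+k\lambda y_j$. Since $k=-1/2$ in $\mathbb F_p$, the linearized equations and Euler's identity give
$$\mathsf C(f^k\nabla y_j)\approx0,\qquad\sum_j\partial_j\Theta(y)\nabla y_j\approx c_1f\lambda'.\tag{7}$$

Let $\pi(t)=d_0P^p\prod(t-b_1^p)$, the product being over the roots $b_1\notin I$ of $G$. It is small, and $\pi(b^p)$ is a unit. By Lemma 3.2.1,
$$\pi\,(x-b)^p\,\nabla y_j\approx\sum_as_{ja}e_a$$
with small $s_{ja}\in\mathcal O[t]$. Reducing modulo $(x-b)^p$ and using (6), we get
$$s_{ja}(b^p)\approx\tfrac12\pi(b^p)\,y_j(b)\,u_a(b).$$

The polynomial $S=\pi\,(x-b)^p\lambda'$ is small and integral, and it is congruent to $\pi(b^p)(x-b)^{p-2}$ modulo $(x-b)^p$. Write $S=\sum_{i<p}x^iS_i(t)$. Then (7) becomes an $F$-linear relation in $K$:
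$$\sum_{j,a}s_{ja}\cdot e_a\,\partial_j\Theta(y)=\sum_iS_i\cdot x^ic_1f .$$

The elements $e_a\partial_j\Theta(y)$ and $x^ic_1f$ do not depend on $b$. Take any $F$-linear functional on their span. After scaling, its values on these elements are represented by small integral polynomials in $t$. Apply it to the relation, evaluate at $t=b^p$, and divide by $\pi(b^p)$. Since $b\in I$ is arbitrary, the functional kills $\frac12\mathbf e\Psi-c_1f\varepsilon^{p-2}$. This holds for every functional, so the lemma follows. ∎

**Lemma 3.3.2.** *Under the hypotheses of Lemma 3.3.1, we have $\Theta=0$.*

*Proof.* Suppose first that $c_0=c_1=0$, so that $\mathbf e\Psi=0$. Differentiating repeatedly by $d/dx\otimes1$ gives $\mathbf e^{(i)}\Psi^{i+1}=0$. The Wronskian of the $e_a$ is nonzero, so $\mathbf e,\dots,\mathbf e^{(p-2)}$ generate the unit ideal. Therefore
$$\Psi^{p-1}=0.\tag{8}$$

*Linear relations.* Let $\sum\gamma_jy_j=0$ with $\gamma_j\in K_0$. In $K_0\otimes_F\mathcal A=\mathcal A[\varepsilon]/(\varepsilon^p)$ we have $\Psi\equiv\varepsilon\sum\hat\gamma_j'\hat y_j$ modulo $\varepsilon^2$. As $\mathcal A$ is reduced, (8) gives $\sum\hat\gamma'_j\hat y_j=0$, and hence $\sum\gamma_j'y_j=0$.

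Take a nonzero relation of minimal support, with one coefficient equal to $1$. Its derivative vanishes, so all $\gamma_j$ lie in $F$. It involves some $h_i$, because the $e_a$ are independent over $F$. Applying $\mathsf Cf^k$ and taking $p$-th roots gives $\sum_{i\le r}\gamma_i^{1/p}h_i=0$. By minimality, the relation involves only the $h_i$ and has coefficients in $\mathbb F_p$. This contradicts $|c\cdot h|\ge\beta$. So the $y_j$, and likewise the $\hat y_j$, are independent over $K_0$.

*Quadratic relations with $c_0=c_1=0$.* By (8) we have $\sum\partial_j\Theta(y)^p\otimes\hat y_j^{\,p}=0$. The $\hat y_j^{\,p}$ are independent over $F$, so every $\partial_j\Theta(y)$ vanishes. The linear case gives $\Theta=0$.

*General quadratic relations.* Taking $p$-th powers in Lemma 3.3.1 and using the symmetry of the Hessian, we get
$$\Big(\sum_ae_a^p\otimes u_a^p\Big)\Big(\sum_jy_j^p\otimes\widehat{\partial_j\Theta(y)}^{\,p}\Big)=0 .$$
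By the previous case, the products $y_i^py_j^p$ with $i\le j$ are independent over $F$. So this is a vanishing product of two linear forms over $\mathcal A$. The coefficients of the first generate the unit ideal, so the second is zero. Again every $\partial_j\Theta(y)$ vanishes, and $\Theta=0$. ∎

### 3.4. Proof of Proposition 3.1.1

In our counterexamples there is a covector $\alpha$ of norm $1$ with $|\alpha\circ\mathsf D|<\beta^N$. Write its components as $\alpha_i=\sum_{j<g-m-\mu}\alpha_{ij}t^{-j-1}$. The value of $\alpha_i$ on $\mathsf C(v)$ is then the coefficient of $x^{-1}$ in $\alpha_iv$.

Compute modulo the elements of $\mathcal O$ of norm $<\beta^N$. The vanishing of $\alpha\circ\mathsf D$ means that
$$\alpha_iG^k=A_i+\rho_i,\qquad\sum_i\alpha_iG^{k-1}h_i=B+\rho,$$
where $A_i$ and $B$ are polynomials, $\deg\rho_i<\nu-g$ and $\deg\rho<\nu-\deg G$.

Put $\eta_i=2GA_i'+G'A_i$. It is $G$-exact, because $G^k\eta_i=2(G^{k+1}A_i)'$. The operator $2G\,d/dx+G'$ kills $\alpha_iG^k$, so $\deg\eta_i<g+\nu-\mu$. The polynomial
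$$c_1=\sum A_ih_i-GB=G\rho-\sum\rho_ih_i$$
has degree $<\nu$. Reducing $\sum\eta_ih_i$ modulo $G$, we find
$$\sum\eta_ih_i=c_0G+c_1G',\qquad\deg c_0\le\nu .$$

Lift these polynomials to $\mathcal O[x]$ with the same degree bounds. By Lemma 3.2.1, each $\eta_i$ is a $K_0$-linear combination of the $e_a$. Also $G,G'\in K_0f+K_0f'$. Lemma 3.3.2 therefore gives $\eta_i=0$ in $K$, and in particular $\bar\eta_i=0$.

Thus $\bar G^{k+1}\bar A_i$ is a $p$-th power. As $\bar G$ is squarefree, $\bar A_i=\bar G^ka_i$ with $a_i\in\kappa[t]$. Consequently
$$\deg_x(\bar\alpha_i-a_i)<\nu-g-k\deg G<-p(g-m-\mu).$$
But $\bar\alpha_i-a_i$ has no term of such low degree. So $\bar\alpha_i=0$ for every $i$, which contradicts $|\alpha|=1$. ∎

## 4. The cohomology of the Igusa covers

### 4.1. The statement

**Theorem 4.1.1.** *For each $r$ there are $\delta_r>0$ and $n_0$ such that the following holds for every odd $n\ge n_0$, every tame coefficient system $\mathcal F$ and every $i>2(1-\delta_r)n$. There is a Frobenius-equivariant isomorphism*
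$$H^i_c(V_r,\mathcal F)\simeq H^i_c(\mathrm{Conf},\mathcal F),$$
*and $\mathrm{GL}_r(\mathbb F_p)$ acts trivially on the left side.*

Fix $r\ge1$. Choose $\delta<1/(100p^2)$, $N$ and $Z$ so that Proposition 3.1.1 holds both for $r$ and for $1$. Let $c(f)$ be $n$ minus the number of distinct nonzero roots of $f$. The locus $c(f)\ge c$ is closed of codimension $\ge c$, and we enlarge $Z$ to contain the locus $c(f)\ge\delta g$. Put
$$m=\lceil10\delta g\rceil,\qquad D=g-m,\qquad u=\lfloor m/(4Np^r)\rfloor,\qquad M=\lfloor\delta g/4\rfloor .$$

Call a tuple $h$ *regular* if $\deg(c\cdot h)\ge g-u$ for all $c\ne0$. Let $V_s'\subset V_s$ be the open set of regular tuples.

**Lemma 4.1.2.** *We have $\dim(V_s\setminus V_s')\le n-u/2$.*

*Proof.* The map $V_s\to\mathrm{Conf}$ is quasi-finite, so we may assume $s=1$. We may also assume $f\notin Z$. Proposition 3.1.1, applied to a constant point with $P=1$, shows that $\mathsf D$ is onto. The variations defining $\mathsf D$ fix $h[1],\dots,h[u]$ and the top $m$ coefficients of $E_f(h)$. Together with (4), this shows that the $g$ coefficients of $E_f(h)$ and the $h[j]$ with $j\le u$ free have independent differentials. ∎

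Let $W$ be the affine space $\mathbb F[t]_{<D}$. Let $X$ be the variety of $(f,h_1,\dots,h_r)$ with $h$ regular, $(f,h_1,\dots,h_{r-1})\in V'_{r-1}$ and $E_f(h_r)\in W$. On $X\times W^\vee$ put
$$\mathcal L=\mathcal F\otimes\mathcal L_\psi\big(\langle\alpha,E_f(h_r)\rangle\big).$$
Integrating over $\alpha$ gives
$$H_c^{i+2D}(X\times W^\vee,\mathcal L)(D)=H^i_c(V_r',\mathcal F).\tag{9}$$

### 4.2. The major arcs

For $l_0\le l$, let $\mathfrak M(l_0,l)\subset W^\vee$ be the set of $\alpha$ for which some nonzero $s\in\mathbb F[t]$ of degree $\le l_0$ satisfies
$$\langle\alpha,t^js\rangle=0\qquad(0\le j<D-l).$$
It is closed and has dimension $\le l_0+l$. Put $\mathfrak M=\mathfrak M(M,M)$ and $\mathfrak m=W^\vee\setminus\mathfrak M$.

**Lemma 4.2.1.** *We have $R\Gamma_c(X\times(\mathfrak M\setminus0),\mathcal L)=0$.*

*Proof.* Fix $f,h_1,\dots,h_{r-1}$ and $\alpha\in\mathfrak M\setminus0$. It suffices to find $\xi$ of degree $<g-u$ such that $E_f(\tau\xi)\in W$ and $\langle\alpha,E_f(\tau\xi)\rangle=\gamma\tau$ for all $\tau$, with $\gamma\ne0$. Translating $h_r$ by $\tau\xi$ then kills the cohomology of the fibre.

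Suppose $\alpha$ vanishes on $\mathbb F[t]_{<D-M}$. Let $t^{g-j}$ be the lowest monomial on which it is nonzero. By (4), $\xi=x^{g-pj+k}$ works.

Otherwise, the restriction of $\alpha$ to $\mathbb F[t]_{<D-M}$ is nonzero and factors through $\mathbb F[t]/(s)$, where we take $\deg s\le M$ minimal. Write $s=\sigma^p$ with $\sigma\in\mathbb F[x]$. The image of $\sigma\mathbb F[x]$ under $\mathsf Cf^k$ is the ideal generated by the largest $p$-th power dividing $f^k\sigma$. Since $f$ is squarefree, this generator is a proper divisor of $s$. By minimality, some multiple $\xi$ of $\sigma$, of degree $<pM$, has $\langle\alpha,\mathsf C(f^k\xi)\rangle\ne0$. Both $\mathsf C(f^k\xi)$ and $\xi^p$ lie in $\mathbb F[t]_{<D-M}$, and $s$ divides $\xi^p$. So $\xi$ works. ∎

### 4.3. The minor arcs

Stratify $X$ by the degrees of all the $c\cdot h$, and let $Y$ be a stratum. Let $\Delta$ be the product of the leading coefficients of the $c\cdot h$ for $c\ne0$. It has weight at most $2up^r$. Put
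$$\Phi=\sum_{i<D}\Phi_it^i=E_f(h_r)/\Delta^{2N}.$$
The weights $w_i$ of the $\Phi_i$ satisfy $w_{i+1}=w_i-2p$ and $w_i\ge pm$. Since $\mathfrak m$ is stable under scaling, on $Y\times\mathfrak m$ we may replace the phase by $\langle\alpha,\Phi\rangle$.

Let $Y'$ be the closure of the graph of $\Phi$ in the affine space of $(f,h,\Phi)$. It is a cone with positive weights, of dimension $\le n+D$, and it contains $Y$ as a dense open set. Its subset $\{\Phi=0\}$ is quasi-finite over $\mathbb A^n$.

On $Y\times W^\vee\times\mathbb G_m$ consider the sheaf $\mathcal F\otimes\mathcal L_\psi(\omega)$, where
$$\omega=\sum_i\langle\alpha,t^i\rangle\,z^{-w_i}\Phi_i .$$
Let $\mathcal K$ be its extension by zero to $Y'\times W^\vee\times\mathbb G_m$. Put $\mathcal N=\imath^*R\jmath_*\mathcal K$, a complex on $Y'\times W^\vee$. It is the Fourier transform of a weighted form of Verdier's specialization [Ve].

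**Lemma 4.3.1.**

*(a) We have $R\Gamma_c(Y'\times\mathfrak m,\mathcal N)\simeq R\Gamma_c(Y\times\mathfrak m,\mathcal L)\otimes R\Gamma_c(\mathbb G_m)[1]$.*

*(b) The complex $\mathcal N$ vanishes where $\Phi\ne0$. Its $!$-pushforward to $Y'$ lies in degrees $2D$ and $2D+1$.*

*Proof.* The sheaf $\mathcal K$ is equivariant for the simultaneous scaling of $Y'$ and $z$. By (S1), $R\jmath_*\mathcal K$ has zero $!$-pushforward to $W^\vee$. Excision along $z=0$, followed by rescaling $Y$ by $z$, gives (a).

Let $\mathcal G$ be $\mathcal F$ on the subvariety $\{\Phi_i=z^{w_i}v_i\text{ for all }i\}$ of $Y\times W\times\mathbb G_m$, extended by zero. Here the $v_i$ are the coordinates of $W$. Then $\mathcal K=\mathrm{FT}(\mathcal G)$, so $\mathcal N=\mathrm{FT}(\imath^*R\jmath_*\mathcal G)$ by (S2). This vanishes where $\Phi\neq0$.

Now let $\mathbb G_m$ act trivially on $Y'$, with weight $1$ on $z$ and with weight $-w_i$ on $v_i$. By (S1), $(R\jmath_*\mathcal G)|_{v=0}=R\jmath_*(\mathcal G|_{v=0})$. The sheaf $\mathcal G|_{v=0}$ is constant in $z$, so this complex lies in degrees $0$ and $1$. Then (S2) gives (b). ∎

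For $f\in\mathbb A^n$, let $\mu_0$ be the multiplicity of $0$ as a root, and let $\mu$ be $n$ minus the number of simple nonzero roots. Put $l_0=\lfloor k\mu_0/p\rfloor$ and $l=\lfloor k\mu/p\rfloor$. Since $\mu_0+\mu\le2c(f)$,
$$l_0+l\le(1-1/p)\,c(f).\tag{10}$$

**Proposition 4.3.2.** *Let $\mathbf y\in Y'$ be a closed point with $\Phi=0$ and $f\notin Z$. If $\alpha\notin\mathfrak M(l_0,l)$, then $\mathcal N_{(\mathbf y,\alpha)}=0$.*

*Proof.* *Step 1: a modification.* Choose an étale neighbourhood $T$ of $\mathbf y$ as in Lemma 2.2.1. On it $f=PG$, where $G$ carries the roots that are simple and nonzero at $\mathbf y$, and $\mathcal F$ depends only on $P$. Let $T^\circ$ be the part of $T$ over $Y$.

Choose $0\le e<p$ with $e+k\mu_0\equiv-1\pmod p$, and put
$$Q=\mathsf C(x^eP^k)=\sum_{i\le l}Q_it^i .$$
After shrinking $T$, the coefficient $Q_{l_0}$ is a unit.

Map $T^\circ\times\mathbb G_m$ to $\mathbb P^l$ by $[Q_iz^{2pi}]_i$, and to a Grassmannian by the row space of the matrix $(\mathsf D\mid\Delta^N\mathrm{Id})$. Let $\tilde T\to T\times\mathbb A^1$ be the closure of the graph. This map is proper, and it is an isomorphism over $T^\circ\times\mathbb G_m$. Define $\tilde{\mathcal N}$ on $\tilde T$ as $\mathcal N$ was defined. By proper base change, it suffices to show that $\tilde{\mathcal N}$ vanishes at $(\tilde{\mathbf y},\alpha)$ for each closed point $\tilde{\mathbf y}$ above $(\mathbf y,0)$.

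Choose a discrete valuation ring centred at $\tilde{\mathbf y}$ whose generic point maps to $T^\circ\times\mathbb G_m$. Over it we have $|c\cdot h|\ge|\Delta|$ and $|E_f(h_i)|<|\Delta|^{2N}$. Apply Proposition 3.1.1 with $\beta=|\Delta|$, or with $\beta\to1$ if $\Delta$ is a unit. It shows that $\Delta^N$ kills the cokernel of $\mathsf D$. So some maximal square submatrix $\mathsf D_0$ of $\mathsf D$ has nonzero Plücker coordinate at $\tilde{\mathbf y}$. Thus $\mathsf D_0^{-1}\mathsf D$ and $\mathsf S=\Delta^N\mathsf D_0^{-1}$ are regular near $\tilde{\mathbf y}$.

Near $\tilde{\mathbf y}$ write $Q_iz^{2pi}=\varpi s_i$, with some $s_i$ equal to $1$. Then $\varpi$ divides $z^{2pl_0}$. At $\tilde{\mathbf y}$ the polynomial $s=\sum s_it^i$ is nonzero and has degree $\le l_0$. By hypothesis, there is $j<D-l$ such that $\gamma=\langle\alpha,t^js(\tilde{\mathbf y})\rangle$ is nonzero.

*Step 2: a homotopy.* On $\tilde T\times\mathbb A^1_\tau$, near the line $\Lambda=\{\tilde{\mathbf y}\}\times\mathbb A^1$, put $\sigma=\tau z^{w_j}/\varpi$. This function is divisible by $z^{w_{j+l_0}}$.

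Let $\zeta$ be the remainder of $x^et^jG^{-k}$ modulo $P^p$. Then $\mathsf C(f^k\zeta)\equiv t^jQ\pmod{P^p}$. Put $j'=\min(j,D-\mu)$. Choose a polynomial $\rho(t)$ of degree $<D$, divisible by $t^{j'}$, with $\rho\equiv\zeta^p\pmod{P^p}$. Set
$$\Phi^*=\Phi+\sigma t^jQ-\sigma^p\Delta^{2N(p-1)}\rho .$$

We realize this change of $\Phi$ by the Newton argument of Tougeron's implicit function theorem. For an unknown vector $v$, let $(b,\xi)$ be $\Delta^N\mathsf Sv$ in the columns of $\mathsf D_0$ and zero in the others. Put
$$f^*=P(G+P^{k+1}b),\qquad h_i^*=h_i+P^{k+1}\xi_i\ \ (i<r),\qquad h_r^*=h_r+P^{k+1}\xi_r+\sigma\Delta^{2N}\zeta .$$
The top $u$ coefficients of the $h_i$ are unchanged, and hence so is $\Delta$. We want
$$E_{f^*}(h_i^*)=0\quad(i<r),\qquad E_{f^*}(h_r^*)=\Delta^{2N}\Phi^* .$$

The differences of the two sides are divisible by $P^p\Delta^{2N}$. The quotient has the form $v+\Gamma(v,\sigma)$, where $\Gamma$ has regular coefficients and lies in $(v)^2+(\sigma)$. So the equation $v+\Gamma=0$ defines an étale neighbourhood $\Omega$ of $\Lambda$, on which $v$ is divisible by $\sigma$.

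The new matrix is $\mathsf D^*=\mathsf D+\Delta^N\mathsf E$, where $\mathsf E$ vanishes when $\sigma$ does. Hence $\mathsf D_0^{-1}(\mathsf D^*\mid\Delta^N\mathrm{Id})$ is regular and agrees along $\Lambda$ with the old matrix. After refining $\Omega$, the starred data therefore define a morphism $\theta\colon\Omega\to\tilde T$. It fixes $z$, $P$ and $\Delta$, contracts $\Lambda$ to $\tilde{\mathbf y}$, and agrees with the projection $\mathrm{pr}$ on $\tau=0$. In particular, $\theta$ and $\mathrm{pr}$ have the same inverse image of $T^\circ$, and $\theta^*\mathcal F=\mathrm{pr}^*\mathcal F$.

*Step 3: the phase.* The term $\sigma t^jQ$ changes $\omega$ by $\tau\langle\alpha,t^js\rangle$. The term in $\sigma^p$ changes it by a regular function divisible by $z$, because $\mu<2\delta g$ and
$$pw_{j+l_0}-w_{j'}\ge(p-1)pm-2p(\mu+l_0)>0 .$$
So $\theta^*\mathcal K\simeq\mathrm{pr}^*\mathcal K\otimes\mathcal L_\psi(\phi)$, where $\phi$ is regular and equals $\gamma\tau$ on $\Lambda\times\{\alpha\}$.

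Restrict the base change map $\theta^*R\jmath_*\mathcal K\to R\jmath_*\theta^*\mathcal K$ to this line. By smooth base change for $\mathrm{pr}$, it becomes a map
$$\tilde{\mathcal N}_{(\tilde{\mathbf y},\alpha)}\otimes\overline{\mathbb Q}_\ell\longrightarrow\tilde{\mathcal N}_{(\tilde{\mathbf y},\alpha)}\otimes\mathcal L_\psi(\gamma\tau).$$
It is the identity at $\tau=0$. It is also zero on cohomology sheaves, since $\mathcal L_\psi(\gamma\tau)$ has no global sections. So the stalk vanishes. ∎

**Corollary 4.3.3.** *We have $H^i_c(X\times\mathfrak m,\mathcal L)=0$ for $i>2n+2D+2-M/p$.*

*Proof.* By Lemma 4.3.1(a), it suffices to prove the same bound for $H_c^i(Y'\times\mathfrak m,\mathcal N)$. We use (S3) with $d=n+2D$.

Consider first the part where $f\notin Z$. If $c(f)\le M$, then $\mathfrak M(l_0,l)\subset\mathfrak M$, so $\mathcal N$ vanishes over $\mathfrak m$. If $c(f)=c>M$, then by (10) the nonzero stalks lie in a set of dimension at most $(n-c)+(1-1/p)c$. So this part contributes only in degrees $\le2n+2D+1-M/p$.

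Now let $Y_Z'$ be the part where $f\in Z$. By Lemma 4.3.1(b), the cohomology of $Y'_Z\times W^\vee$ lies in degrees $\le2(n-\delta g)+2D+1$. By (S3), that of $Y_Z'\times\mathfrak M$ lies in degrees $\le2n+2D+1-\delta g+2M$. Excision bounds the cohomology of $Y_Z'\times\mathfrak m$, and the corollary follows. ∎

### 4.4. Proof of Theorem 4.1.1

Let $i>2n+3-\min(u,M/p)$. By (9), Lemma 4.2.1 and Corollary 4.3.3, restriction to $\alpha=0$ gives
$$H^i_c(V_r',\mathcal F)\simeq H_c^{i+2D}(X,\mathcal F)(D).$$
By (4), $X$ is the complement in $V_{r-1}'\times\mathbb A^D$ of a closed set of fibrewise codimension $\ge u/2$. So the trace map identifies the right side with $H_c^i(V_{r-1}',\mathcal F)$. Lemma 4.1.2 now gives
$$H^i_c(V_r,\mathcal F)\simeq H^i_c(V_{r-1},\mathcal F),$$
and induction on $r$ yields the isomorphism of the theorem.

These maps commute with Frobenius. They also commute with the subgroup of $\mathrm{GL}_r(\mathbb F_p)$ fixing $h_1,\dots,h_{r-1}$, which therefore acts trivially. Its conjugates generate the whole group. ∎

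## 5. The distribution of class groups

### 5.1. Proof of the main estimate

Let $\mathcal P$ be the permutation sheaf of the roots of $f$, and let $\mathcal H$ be the sheaf with stalks $H^1(C_f)$. For $H$ of order prime to $p$, let $\mathcal I_H$ be the permutation sheaf of the injections $H\to J_f$.

These sheaves are equivariant under $(x,y)\mapsto(\lambda^2x,\lambda^ny)$. When the roots of $f$ are rational, $C_f$ acquires semistable reduction over a quadratic extension, so wild inertia acts trivially. Hence they are tame coefficient systems, and so are their exterior powers and tensor products.

On $\mathcal H_n$, the von Mangoldt function is $\sum_j(-1)^{j-1}j\operatorname{tr}\wedge^j\mathcal P$ and the Möbius function is $(-1)^n\operatorname{tr}\wedge^n\mathcal P$. Furthermore,
$$\#\mathrm{Sur}(\mathrm{Cl}_f,H)=\operatorname{tr}\mathcal I_H,\qquad L(s,\chi_f)=\sum_j(-q^{-s})^j\operatorname{tr}\wedge^j\mathcal H .$$

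**Lemma 5.1.1.** *Let $\mathcal F$ be a tensor product of a fixed number of sheaves $\wedge^j\mathcal P$, $\wedge^j\mathcal H$ and $\mathcal I_H$. Then $\sum_i\dim H^i_c(V_r,\mathcal F)\le C^n$, with $C$ independent of $n$ and of the exponents $j$.*

*Proof.* We use [Ka, Theorem 12]. If $V\subset\mathbb A^a$ is defined by $b$ equations of degree $\le d$, and $\deg\phi\le d$, then
$$\sum_i\dim H^i_c(V,\mathcal L_\psi(\phi))\le3(2d+2)^{a+b}.$$
So it suffices to use $O(n)$ variables and equations of bounded degree.

By excision and induction on $r$, we may drop the independence of the $h_i$. Coprimality conditions, including squarefreeness, are expressed by Bézout identities with their unique solutions.

Let $\mathcal L_\chi$ be the quadratic Kummer sheaf. Geometrically, $\wedge^j\mathcal P$ is the pushforward of $\mathcal L_\chi(\mathrm{Res}(a,a'))$ from the space of monic divisors $a$ of $f$ of degree $j$. By the Künneth formula for symmetric powers, $\wedge^j\mathcal H[-j]$ is the $!$-pushforward of $\mathcal L_\chi(\mathrm{Res}(a,f))$ from the space of monic $a$ of degree $j$ prime to $f$.

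For coprime $a$ and $b$, consider the quadratic form on $\mathbb F[x]_{<j}$ that sends $v$ to the coefficient of $x^{j-1}$ in $bv^2\bmod a$. Its determinant is $\pm\mathrm{Res}(a,b)$. So $\mathcal L_\chi(\mathrm{Res}(a,b))[-j]$ is geometrically the $!$-pushforward of $\mathcal L_\psi$ of this form. Taking the quotient and remainder of $bv^2$ as new variables gives cubic equations.

Finally, let $e$ be the exponent of $H$. The sheaf $\mathcal I_H$ is a summand of a tensor power of the permutation sheaf of $J_f[e]$. Each point of $J_f$ is represented by a unique ideal $(a,y-b)$, with $a$ monic of degree $j\le g$, with $\deg b<j$, and with $a\mid f-b^2$. It is killed by $e$ exactly when
$$\phi_1\,(y+b)^e=a^e\phi_2$$
for functions $\phi_1,\phi_2$ on the affine curve, where $\phi_1$ has a pole of order $ej$ and leading coefficient $1$. This linear system in $\phi_1,\phi_2$ has at most one solution. So each of the $g+1$ strata of $J_f[e]$ has equations of the required size. ∎

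**Theorem 5.1.2.** *For $\gamma\in\mathrm{GL}_r(\mathbb F_p)$, let $N_\gamma(f)$ be the number of injections $\mathbb F_p^r\to J_f[p](\mathbb F)$ that carry $\gamma$ to the $q$-Frobenius. For every weight $w$ and every odd $n\ge n_0$,*
$$\Big|\sum_{f\in\mathcal H_n}w(f)\big(N_\gamma(f)-1\big)\Big|\le C^nq^{(1-\delta_r)n}.$$

*Proof.* The weight is a combination, with coefficients of total size $n^{O(1)}$, of trace functions of sheaves $\mathcal F$ as in Lemma 5.1.1, twisted to be pure of weight zero. Apply the trace formula to $V_r$, with Frobenius twisted by $\gamma$, and to $\mathrm{Conf}$. The terms of degree $>2(1-\delta_r)n$ cancel by Theorem 4.1.1. By Deligne's theorem, the remaining eigenvalues have absolute value at most $q^{(1-\delta_r)n}$. Lemma 5.1.1 bounds their number. ∎

Since $\mathrm{Cl}_f=J_f(\mathbb F_q)$, the case $\gamma=1$ is (1). Taking $w$ to be the von Mangoldt function, whose sum over $\mathcal H_n$ is asymptotic to $q^n$, gives (2) as soon as $q^{\delta_r}>C$.

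### 5.2. Prime discriminants

**Corollary 5.2.1.** *Let $q$, a power of $p$, and the odd integer $n$ tend to infinity in any manner. The proportion of irreducible $f\in\mathcal H_n$ for which $\mathrm{Cl}_f$ has $p$-rank $s$ tends to*
$$p^{-s^2}\prod_{i\ge1}(1-p^{-i})\prod_{i=1}^s(1-p^{-i})^{-2}.$$

*Proof.* By (1), all the $(\mathbb Z/p)^r$-moments tend to $1$. Random $\mathbb F_p$-vector spaces with this property converge to the stated law [Wo, Theorem 3.1]. ∎

**Corollary 5.2.2.** *Fix $j\ge1$, and let $q$ be large in terms of $p$ and $j$. Let $E/\mathbb F_q$ be an ordinary elliptic curve and $E^f/\mathbb F_q(x)$ its quadratic twist by $f$. The average of $(\#\mathrm{Sel}_p(E^f))^j$ over irreducible $f\in\mathcal H_n$ tends to the number of subspaces of $\mathbb F_p^{2j}$. For $j=1$ this is $p+3$.*

*Proof.* We split the Selmer group into its Frobenius and Verschiebung parts, as in [Mi] and [LLTT, §3]. Write $E[p]=B\times B^D$, with $B$ étale, and let Frobenius act on $B$ by $a\in\mathbb F_p^\times$.

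Since $E$ has good reduction everywhere, $\mathrm{Sel}_p(E^f)$ is the anti-invariant part of $H^1_{\rm fl}(C_f,E[p])$. This is the group of Frobenius invariants in
$$\mathrm{Hom}\big(J_f[p](\mathbb F),B\big)\oplus\mathrm{Hom}\big(B,J_f[p](\mathbb F)\big).$$
Its order is the square of the order of the $a$-eigenspace in $J_f[p](\mathbb F)$. Sort the $2j$-tuples in that eigenspace by their space of relations, and apply Theorem 5.1.2 with $\gamma=a\cdot\mathrm{Id}$. ∎

### 5.3. Comparison with [LL]

Let $H$ be an abelian group of odd order prime to $q$, with $q$ large in terms of $H$. By [LL, Theorem 1.2.1], the average of $\#\mathrm{Sur}(\mathrm{Cl}_f,H)$ over $\mathcal H_n$ tends to $\#(\wedge^2H)[q-1]$ as $n\to\infty$ through odd integers.

For $A=H\times(\mathbb Z/p)^r$ we have
$$\#\mathrm{Sur}(\mathrm{Cl}_f,A)=\#\mathrm{Sur}(\mathrm{Cl}_f,H)\cdot\#\mathrm{Sur}\big(\mathrm{Cl}_f,(\mathbb Z/p)^r\big).$$
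By (1), with the first factor as the weight, the $A$-moment and the $H$-moment have the same limit. Since $p\nmid q-1$, we also have $(\wedge^2A)[q-1]=(\wedge^2H)[q-1]$. This proves (3), and completes the proof of Theorem 1.
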